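\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}\vskip 0.1in}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\def\proof{\smallskip\noindent{\bf Proof:} }
\def\bF{{\mathbb F}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\cd{{\mathcal D}}
\def\cz{{\mathcal Z}}
\def\ct{{\mathcal T}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\CH}{CH}

\title{Non-amenable algebraic skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\bf Abstract.} Over every countable field we construct a finitely
generated non-amenable skew field that is algebraic over its center. It contains
no noncommutative free algebra, so the analogue of von Neumann's problem for skew
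fields has a negative answer. Its isoperimetric constant can be made arbitrarily
close to that of the free field, and the limiting value is attained only by the
free field. The construction also gives counterexamples to Kurosh's problem for
division rings in every characteristic.
\vskip 0.2in

\section{Introduction}

\begin{definition}
Let $A$ be a unital algebra over a commutative field $k$ and let
$x=(x_1,\dots,x_d)\in A^d$. For a subspace $V\subseteq A$ put
$V^+=V+x_1V+\dots+x_dV$. The isoperimetric constant of $x$ is
$$h_k(x;A)=\inf_V\frac{\dim_k V^+}{\dim_k V}\,,$$
where $V$ runs through the non-zero finite dimensional $k$-subspaces of $A$.
The algebra $A$ is amenable if $h_k(x;A)=1$ for every finite tuple $x$.
\end{definition}

Elek \cite{E1} proved that amenability passes to subskewfields and that Cohn's
free field over $\bC$ is non-amenable. He later extended the second result to
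all base fields \cite[Theorem 4]{E2}. Hence a skew field that contains a
noncommutative free field is non-amenable; see \cite{FF,FFS} for applications.
The converse is the skew field version of von Neumann's problem, which for groups
was answered in the negative by Olshanskii \cite{Ol}. We show that the converse
fails over every countable field, and we determine how much expansion is needed
to force a free field.

\begin{theorem}\label{main}
Let $k$ be a commutative field and let $d\geq 2$.
\begin{description}
\item{(a)} If $D$ is a skew field over $k$ and $x\in D^d$, then
$h_k(x;D)\leq d$. Equality holds if and only if $x_1,\dots,x_d$ freely generate
a free field over $k$.
\item{(b)} Let $k$ be finite or countably infinite, and let $0<\epsilon<1$.
There is a countable skew field $D$ over $k$ that is algebraic over its center,
is generated by $d$ elements as an algebra over its center, and satisfies
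$$h_k(z;D)>d-\epsilon$$
for every finite tuple $z$ that generates $D$ over its center.
\item{(c)} The skew field in (b) is non-amenable and contains no noncommutative
free algebra. In particular, it contains no noncommutative free field.
\end{description}
\end{theorem}

By (a), the bound in (b) cannot be improved to $d$. The skew field in (b) is
infinite dimensional over its center, so it is a counterexample to Kurosh's
problem for division rings. The first such counterexample was recently given by
OpenAI \cite{OAI}. That theorem is in characteristic zero and makes no assertion
about amenability. Its proof imposes algebraic relations one at a time, by formal
deformations that retain two free parameters. We impose any finite number of them
at once, by an equivariant intersection argument that retains almost all
parameters and works in every characteristic. We use no result of \cite{OAI}, but
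our last step, the passage to a subalgebra of an ultraproduct of finite
dimensional division algebras, is the same as there.

The plan of the proof comes from group theory. Osin \cite{Os} and Schlage-Puchta
\cite{SP} obtained non-amenable torsion groups by imposing relations of small
total cost, and Proposition \ref{expansion} is modelled on the inequality of
Lyons, Pichot and Vassout \cite{LPV} between the first $\ell^2$-Betti number and
the isoperimetric constant. The use of points of degree prime to a given prime in
Section 4 is in the spirit of the algebraic proofs of the Borsuk--Ulam theorem
\cite{Pf}. Part (a) is an elementary consequence of Cohn's theory; an operator
algebraic criterion for generating the free field is given in \cite{MSY}.
For uncountable $k$, in particular for $k=\bC$, we do not know whether a
non-amenable skew field over $k$ must contain a free field.

\section{The isoperimetric constant and the free field}

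A real function $\phi$ on the finite dimensional subspaces of a vector space is
called submodular if $\phi(0)=0$ and
$$\phi(U+V)+\phi(U\cap V)\leq\phi(U)+\phi(V)\,.$$
Since $(U+V)^+=U^++V^+$ and $(U\cap V)^+\subseteq U^+\cap V^+$, the function
$\dim V^+-c\dim V$ is submodular for every real $c$. The following lemma is a
standard minimality argument.

\begin{lemma}\label{sub}
Let $\phi$ be submodular and invariant under a group $H$ of linear automorphisms.
If $\phi$ takes a negative value, then there is a subspace $V_0\neq0$ such that
$\phi(U)<0$ for every non-empty finite sum $U$ of $H$-translates of $V_0$.
\end{lemma}
\proof
Choose $V_0$ of least dimension with $\phi(V_0)<0$. If a translate $V_1$ is not
contained in $U$, then $\dim(U\cap V_1)<\dim V_0$, so $\phi(U\cap V_1)\geq0$ and
$\phi(U+V_1)\leq\phi(U)+\phi(V_0)$. The lemma follows by induction on the number
of translates. \qed

Greenfeld \cite{Gr} proved that amenability does not depend on the base field.
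We need the corresponding statement for the isoperimetric constant. It is
implicit in his argument, and we include a short proof.

\begin{proposition}\label{base}
If $k\subseteq K$ are commutative fields and $A$ is a $K$-algebra, then
$h_k(x;A)=h_K(x;A)$ for every tuple $x$.
\end{proposition}
\proof
Let $V\neq0$ be a finite dimensional $k$-subspace. Choose $K$-bases of $KV$ and
$KV^+$ inside $V$ and $V^+$, respectively. Let $C\subseteq K$ be a finite
dimensional $k$-subspace containing $1$ and the coordinates of all elements of
$V$ and $V^+$ in these bases. For $W=V$ and for $W=V^+$ we have
$$\dim_kC^n\cdot\dim_KKW\leq\dim_kC^nW\leq\dim_kC^{n+1}\cdot\dim_KKW\,.$$
As $\dim_kC^n$ grows at most polynomially, $\dim_kC^{n+1}/\dim_kC^n\to1$ along a
subsequence. Along this subsequence
\begin{equation}\label{limit}
\frac{\dim_k(C^nV)^+}{\dim_kC^nV}\longrightarrow\frac{\dim_K(KV)^+}{\dim_KKV}\,.
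\end{equation}
Every finite dimensional $K$-subspace has the form $KV$, so
$h_k(x;A)\leq h_K(x;A)$.

Now let $c>h_k(x;A)$. Apply Lemma \ref{sub} to $\dim_kV^+-c\dim_kV$ and $H=K^*$.
For $V=V_0$ the spaces $C^nV_0$ are sums of translates of $V_0$, so the left side
of (\ref{limit}) is less than $c$. Hence $h_K(x;A)\leq c$. \qed

We recall two facts from \cite[Chapters 4 and 6]{Co}. An $n\times n$ matrix over
$k\langle X_1,\dots,X_d\rangle$ is full if it is not the product of an
$n\times(n-1)$ and an $(n-1)\times n$ matrix. It is linear if its entries have
degree at most one.
\begin{description}
\item{(F1)} A tuple $x\in D^d$ freely generates a free field, that is,
$X_i\mapsto x_i$ extends to an embedding of the free field into $D$, if and only
if $L(x)$ is invertible for every full linear matrix $L$.
\item{(F2)} A linear $n\times n$ matrix $L$ is not full if and only if there are
$P,Q\in GL_n(k)$ such that $PLQ$ has a $p\times q$ block of zeros with $p+q>n$.
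\end{description}

\begin{proposition}\label{free}
Let $D$ be a skew field over $k$, $d\geq2$ and $x\in D^d$. If $x$ freely
generates a free field, then $\dim_kV^+\geq d\dim_kV+1$ for every finite
dimensional $V\neq0$, and $h_k(x;D)=d$. Otherwise $h_k(x;D)<d$.
\end{proposition}
\proof
Put $\phi(V)=\dim V^+-d\dim V$. Given a basis $v_1,\dots,v_m$ of $V$, a relation
of $V$ is a row $(l_1,\dots,l_m)$ of polynomials of degree at most one with
$\sum_al_a(x)v_a=0$. The relations form a $k$-space of dimension
$(d+1)m-\dim V^+=m-\phi(V)$.

Suppose that $x$ freely generates a free field, and that $V\neq0$ has least
dimension $m$ subject to $\phi(V)\leq0$. Then $m$ independent relations form a
linear $m\times m$ matrix $L$ for which $L(x)$ is not invertible. By (F1) and
(F2), after a change of basis there are $p$ independent relations involving only
$m-q$ of the basis vectors, where $p+q>m$. Here $0<q<m$, since $p\leq m$ and the
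relations are non-zero. These $m-q$ vectors span a space $V'$ with
$\phi(V')\leq m-q-p<0$, contrary to minimality. Thus $\phi(V)\geq1$ for all
$V\neq0$. The span of $1,x_1,\dots,x_1^{m-1}$ has dimension $m$ and $\phi\leq1$,
so $h_k(x;D)=d$.

Suppose that $x$ does not freely generate a free field. Then $L(x)v=0$ for some
full linear $n\times n$ matrix $L$ and some non-zero column $v\in D^n$. After
multiplying $L$ on the right by an element of $GL_n(k)$, we may assume that
$v=(v_1,\dots,v_m,0,\dots,0)^T$ with $v_1,\dots,v_m$ independent over $k$. The
rows of the first $m$ columns of $L$ are relations of the span $V$ of the $v_a$.
They span a space of dimension at least $m$, since otherwise row operations would
produce an $(n-m+1)\times m$ block of zeros. Hence $\phi(V)\leq0$.

Now take $V\neq0$ of least dimension with $\phi(V)\leq0$. It remains to find a
space with $\phi<0$, so we may assume that $\phi(V)=0$. As $d\geq2$, there is
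$u\in V^+\setminus V$. Pick $0\neq v\in V$ and put $g=v^{-1}u$. Then $Vg\neq V$
and $\phi(Vg)=0$. If $V\cap Vg\neq0$, then $\phi(V\cap Vg)\geq1$ by minimality,
and $\phi(V+Vg)<0$ by submodularity. If $V\cap Vg=0$, then $\phi(V+Vg)<0$ because
$0\neq u\in V^+\cap V^+g$. \qed

\noindent This proves Theorem \ref{main}(a).

\section{Transcendence degree and expansion}

\begin{definition}
Let $Z\subseteq\Omega$ be commutative fields. A division form of $M_N(\Omega)$
over $Z$ is a $Z$-subalgebra $\Delta\subseteq M_N(\Omega)$ that is a skew field
and for which $\Delta\otimes_Z\Omega\to M_N(\Omega)$ is an isomorphism.
\end{definition}
Thus $\Delta$ is a division algebra of dimension $N^2$ over its center $Z$. For a
tuple $z$ of matrices and a subfield $E\subseteq\Omega$, we write $\trdeg_E(z)$
for the transcendence degree over $E$ of the field generated by $E$ and the
entries of $z$. The next proposition says that a tuple depending on many
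parameters expands subspaces.

\begin{proposition}\label{expansion}
Let $\Delta$ be a division form of $M_N(\Omega)$ over $Z$, let $E\subseteq Z$ be
a subfield and let $z\in\Delta^q$. Let $v_1,\dots,v_r$ belong to the $E$-algebra
generated by $z$, and let $m\leq r$. Suppose that $v_1,\dots,v_m$ are independent
over $Z$ and that
$$z_iv_a\in Ev_1+\dots+Ev_r\qquad(1\leq i\leq q,\ 1\leq a\leq m)\,.$$
Then $rN^2\geq m\cdot\trdeg_E(z)$.
\end{proposition}
\proof
Let $L$ be the field generated over $E$ by the entries of $z$. The
$E$-derivations $\partial:L\to\Omega$ form an $\Omega$-space of dimension at
least $\trdeg_E(z)$. They act entrywise on $M_N(L)$, and each is determined by
$\partial z=(\partial z_1,\dots,\partial z_q)$. So the space
$T\subseteq M_N(\Omega)^q$ of all tuples $\partial z$ has
$\dim_\Omega T\geq\trdeg_E(z)$.

For $\xi\in T$ and $b\in M_N(\Omega)$ define a $Z$-linear map
$$f_{\xi,b}:\Delta^q\to M_N(\Omega),\qquad
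f_{\xi,b}(u_1,\dots,u_q)=\sum_i\xi_iu_ib\,.$$
Let $\ct$ be the $\Omega$-span of these maps. The map sending $a\otimes b$ to
$u\mapsto aub$ is an isomorphism from $M_N(\Omega)\otimes_\Omega M_N(\Omega)$
onto ${\rm End}_\Omega(M_N(\Omega))$, and $\Delta$ spans $M_N(\Omega)$. Hence
$\dim_\Omega\ct=N^2\dim_\Omega T$.

For a $Z$-subspace $V\subseteq\Delta$ let $\ct_V$ consist of the elements of
$\ct$ that vanish on $V^q$, and put
$$\phi(V)=\dim_\Omega(\ct/\ct_V)-\dim_\Omega T\cdot\dim_ZV\,.$$
Since $\ct_{U+V}=\ct_U\cap\ct_V$ and $\ct_{U\cap V}\supseteq\ct_U+\ct_V$, the
function $\phi$ is submodular. It is invariant under right multiplication by
$g\in\Delta^*$, because $f_{\xi,b}(u_1g,\dots,u_qg)=f_{\xi,gb}(u_1,\dots,u_q)$.
Moreover $\phi(\Delta)=0$. As $\Delta$ is a skew field, it is a finite sum of
right translates of any non-zero subspace. By Lemma \ref{sub}, $\phi$ takes no
negative value.

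Let $V=Zv_1+\dots+Zv_m$ and write $z_iv_a=\sum_jc_{iaj}v_j$ with
$c_{iaj}\in E$. Applying $\partial$ and multiplying on the right by $b$, we get
$$(\partial z_i)v_ab=\sum_{j=1}^rc_{iaj}p_j-z_ip_a\,,\qquad
\mbox{where }p_j=(\partial v_j)b\,.$$
The left sides determine the restriction of $f_{\partial z,b}$ to $V^q$. So all
these restrictions lie in the image of one $\Omega$-linear map defined on the
space $M_N(\Omega)^r$ of tuples $(p_1,\dots,p_r)$. Therefore
$rN^2\geq\dim_\Omega(\ct/\ct_V)\geq m\dim_\Omega T$. \qed

\section{Division algebras with prescribed algebraic elements}

In this section $k$ is algebraically closed, $\ell$ is a prime different from its
characteristic, and $N=\ell^n$. We write $\tau=\frac1N{\rm Tr}$. A trace
polynomial is a polynomial in the noncommuting variables $X_1,\dots,X_d$ whose
coefficients are polynomials over $k$ in central symbols $\tau(u)$, where $u$
runs through the words in the $X_i$. It defines a polynomial map $M_N^d\to M_N$
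that commutes with conjugation. The degree of a matrix is the degree of its
minimal polynomial. For an element of a division form over $Z$, this equals its
degree over $Z$.

\begin{proposition}\label{key}
Let $w_1,\dots,w_s$ be trace polynomials and let $B_1,\dots,B_s\leq N$ be powers
of $\ell$. Then there are fields $k\subseteq Z\subseteq\Omega$, a division form
$\Delta$ of $M_N(\Omega)$ over $Z$, and a tuple $x\in\Delta^d$ such that $w_j(x)$
has degree at most $B_j$ for every $j$, and
$$\trdeg_k(x)\geq N^2\Bigl(d-\sum_{j=1}^s\frac1{B_j}\Bigr)-2n\,.$$
\end{proposition}

We need some preparation. Let $\zeta\in k$ be a primitive $\ell$-th root of
unity and write $M_N(k)=M_\ell(k)^{\otimes n}$. Let $e_{2i-1}$ and $e_{2i}$ be
the matrix ${\rm diag}(1,\zeta,\dots,\zeta^{\ell-1})$ and the cyclic shift
matrix, placed in the $i$-th factor. Then $e_i^\ell=1$, any two of the $e_i$
commute up to a power of $\zeta$, and the monomials
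$$e^\alpha=e_1^{\alpha_1}\cdots e_{2n}^{\alpha_{2n}},\qquad
\alpha\in I=\{0,\dots,\ell-1\}^{2n},$$
form a basis of $M_N(k)$. The group $G=\mu_\ell^{2n}$ acts on $M_N$ by
$g\cdot e^\alpha=g^\alpha e^\alpha$. Each $g$ acts as conjugation by a suitable
monomial, so trace polynomials are $G$-equivariant maps.

For a smooth $G$-variety $X$, let $A_G(X)=\CH^*_G(X)/\ell$ be its equivariant
Chow ring modulo $\ell$. We use the following standard facts \cite{EG},
\cite[Chapter 2]{To}.
\begin{description}
\item{(C1)} There are compatible pull-back homomorphisms for equivariant
morphisms, for passage to a subgroup, and for extension of the ground field. An
invariant closed subvariety $S\subseteq X$ of codimension $r$ has a class $[S]$
of degree $r$, which restricts to zero on $X\setminus S$. These classes are
compatible with products, subgroups and field extensions.
\item{(C2)} For a linear representation $W$ we have
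$A_G(W)=A_G({\rm point})=\bF_\ell[t_1,\dots,t_{2n}]$. The character
$g\mapsto g^\alpha$ has first Chern class $\sum_i\alpha_it_i$.
\item{(C3)} If $S$ is smooth at a fixed point, then the restriction of $[S]$ to
this point is the top Chern class of the normal space, that is, the product of
the first Chern classes of its characters.
\item{(C4)} If $X\to Y$ is a $G$-torsor, then $A_G(X)=\CH^*(Y)/\ell$, and $t_i$
corresponds to the first Chern class of the line bundle associated with the
character $g\mapsto g_i$.
\end{description}

\begin{lemma}\label{sheet}
Let $B=\ell^b\leq N$. There is a $G$-invariant closed subvariety
$S_B\subseteq M_N$ of codimension at most $N^2/B$ that consists of matrices of
degree at most $B$ and has $[S_B]\neq0$ in $A_G(M_N)$.
\end{lemma}
\proof
Put $m=N/B$. Let $S_B$ be the closure of the set of diagonalizable matrices with
$B$ distinct eigenvalues, each of multiplicity $m$. It is irreducible and
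invariant under conjugation. Its elements have degree at most $B$, since the
linear dependence of $1,w,\dots,w^B$ is a closed condition on $w$.

Write $M_N=M_B\otimes M_m$, where $M_B$ is the product of the first $b$ factors.
Let $v=v_0\otimes1$, where $v_0$ is diagonal with distinct entries. The
centralizer $C=k[v_0]\otimes M_m$ of $v$ consists of the block diagonal matrices,
and $M_N=C\oplus[M_N,v]$. Let $C_0=k[v_0]\otimes1$, and let $C^\circ\subseteq C$
be the open set where the $B$ blocks have pairwise disjoint spectra. The degree
of an element of $C^\circ$ is the sum of the degrees of its blocks. Hence
$S_B\cap C^\circ=C_0\cap C^\circ$ as sets.

The map $\pi:GL_N\times C^\circ\to M_N$, $(g,c)\mapsto gcg^{-1}$, is smooth at
$(1,v)$ because its differential there is surjective. We have
$\pi^{-1}(S_B)=GL_N\times(C_0\cap C^\circ)$ as sets. Near $(1,v)$ this is an
equality of schemes, since a smooth pull-back of a reduced scheme is reduced.
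Thus $S_B$ is smooth at $v$, with tangent space $C_0\oplus[M_N,v]$ and normal
space $C/C_0$. In particular, its codimension is $B(m^2-1)\leq N^2/B$.

Let $H=\mu_\ell^{2(n-b)}$ be the subgroup of $G$ on which the first $2b$
coordinates are trivial. It fixes $v$, and each of its characters occurs exactly
once in $M_m$. So $C/C_0$ is the sum of $B$ copies of each non-trivial character
of $H$. By (C2) and (C3), applied to $H$, the restriction of $[S_B]$ to $H$ and
to the point $v$ is a product of non-zero linear forms in
$\bF_\ell[t_{2b+1},\dots,t_{2n}]$. Hence it is non-zero, and so is $[S_B]$. \qed

\smallskip\noindent{\bf Proof of Proposition \ref{key}:}
Let $W=M_N^s$ and $S=S_{B_1}\times\dots\times S_{B_s}\subseteq W$. The
codimension $R$ of $S$ satisfies $R\leq N^2\sum_j1/B_j$. Since
$\bF_\ell[t_1,\dots,t_{2n}]$ is a domain, the class $\sigma=[S]=\prod_j[S_{B_j}]$
is a non-zero homogeneous polynomial of degree $R$. Fix a monomial
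$t_1^{m_1}\cdots t_{2n}^{m_{2n}}$ that occurs in $\sigma$. Then $\sum_im_i=R$.

For $1\leq i\leq2n$ take a vector of variables $y_i=(y_{i0},\dots,y_{im_i})$.
There are $R+2n$ variables in all. For $1\leq p\leq d$ and $\alpha\in I$, let
$P_{p\alpha}(y)$ be the generic polynomial that is homogeneous of degree
$\alpha_i$ in $y_i$ for each $i$. The coefficients of all these polynomials are
independent indeterminates over $k$; let $F_0$ be the field they generate. Let
$F$ be the iterated Laurent series field over $F_0$ in further indeterminates
$a_{ij}$, $1\leq i\leq2n$, $0\leq j\leq m_i$. It carries a Henselian valuation
$\val$, whose value group $\Gamma$ is free abelian with basis $\val(a_{ij})$. Let
$\Omega$ be an algebraic closure of $F$, to which $\val$ extends uniquely. Put
$$Q_i(y_i)=\sum_{j=0}^{m_i}a_{ij}y_{ij}^\ell\,.$$

\begin{lemma}\label{division}
Let $Z\subseteq\Omega$ be a finite extension of $F$ of degree prime to $\ell$,
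and let $y_i\in Z^{m_i+1}$ be non-zero vectors, $1\leq i\leq2n$. Then
$Q_i(y_i)\neq0$ for all $i$. If $\lambda_i\in\Omega$ satisfy
$\lambda_i^\ell Q_i(y_i)=1$, then
$\Delta=\bigoplus_{\alpha\in I}Z\lambda^\alpha e^\alpha$ is a division form of
$M_N(\Omega)$ over $Z$.
\end{lemma}
\proof
Let $\Gamma'$ be the value group of $Z$. Taking norms gives
$[Z:F]\,\Gamma'\subseteq\Gamma$, so the $\val(a_{ij})$ are linearly independent
in $\Gamma'/\ell\Gamma'$. The non-zero terms of $Q_i(y_i)$ therefore have
distinct values. Hence $Q_i(y_i)\neq0$, and its value is congruent modulo
$\ell\Gamma'$ to $\val(a_{ij})$ for some $j$. Consequently the values of the
$Q_i(y_i)$ are independent in $\Gamma'/\ell\Gamma'$, and the values
$\val(\lambda^\alpha)$, $\alpha\in I$, are pairwise incongruent modulo $\Gamma'$.

As $\lambda_i^\ell\in Z$, the space $\Delta$ is a $Z$-algebra, and clearly
$\Delta\otimes_Z\Omega=M_N(\Omega)$. In a non-zero element
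$\sum c_\alpha e^\alpha$ of $\Delta$ the non-zero coefficients
$c_\alpha\in Z\lambda^\alpha$ have distinct values, so there is a unique term of
least value. When two non-zero elements are multiplied, the product of these two
terms has strictly smaller value than every other product of terms, so it cannot
cancel. Thus $\Delta$ is a finite dimensional domain, hence a skew field. \qed

Let $X$ be the smooth affine $F$-variety defined by $Q_i(y_i)=1$,
$1\leq i\leq2n$. The group $G$ acts on it by $y_i\mapsto g_iy_i$. This makes $X$
a $G$-torsor over the open set
$$Y=\{Q_1\cdots Q_{2n}\neq0\}\subseteq
\bP=\bP^{m_1}_F\times\dots\times\bP^{m_{2n}}_F\,,$$
which has dimension $R$. By Lemma \ref{division}, every closed point of
$\bP\setminus Y$ has degree divisible by $\ell$. The localization sequence
\cite[Proposition 1.8]{Fu} shows that the degree of zero-cycles on $\bP$ induces
a homomorphism
$$\deg:\CH_0(Y)/\ell\to\bF_\ell\,.$$
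Under (C4), $t_i$ is, up to sign, the hyperplane class of the $i$-th factor. So
the monomial $t_1^{m_1}\cdots t_{2n}^{m_{2n}}$ defines a zero-cycle class with
$\deg=\pm1$, and all other monomials of degree $R$ vanish on $Y$. Therefore
\begin{equation}\label{degree}
\deg(\sigma)\neq0\,.
\end{equation}

Define $x_p(y)=\sum_\alpha P_{p\alpha}(y)e^\alpha$ for $1\leq p\leq d$. The map
$y\mapsto x(y)$ is $G$-equivariant, and hence so is
$$\Psi:X\to W_F,\qquad\Psi(y)=\bigl(w_1(x(y)),\dots,w_s(x(y))\bigr)\,.$$
By (C2), $\Psi^*[S]$ is the image of the polynomial $\sigma$ in
$A_G(X)=\CH^*(Y)/\ell$. By (C1), it restricts to zero on the complement of the
closed set $Y_0=\Psi^{-1}(S)/G\subseteq Y$. By the localization sequence, it is
represented by a zero-cycle supported on $Y_0$. Now (\ref{degree}) shows that
$Y_0$ has a closed point whose residue field $Z\subseteq\Omega$ has degree prime
to $\ell$ over $F$.

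Choose homogeneous coordinates $y_i\in Z^{m_i+1}$ for this point, and take
$\lambda_i$ and $\Delta$ as in Lemma \ref{division}. The point
$\tilde y=(\lambda_1y_1,\dots,\lambda_{2n}y_{2n})\in X(\Omega)$ lies above it, so
$\Psi(\tilde y)\in S$. Put $x=x(\tilde y)$. Then
$$x_p=\sum_\alpha P_{p\alpha}(y)\lambda^\alpha e^\alpha\in\Delta\,,$$
and $w_j(x)\in S_{B_j}$ has degree at most $B_j$.

It remains to count parameters. Each vector $\tilde y_i$ is non-zero, so in each
of the $dN^2$ polynomials $P_{p\alpha}$ we can mark one monomial that does not
vanish at $\tilde y$. The element $P_{p\alpha}(\tilde y)$ is a $k$-linear
combination of the entries of $x_p$. Hence the coefficients of the marked
monomials lie in the field generated over $k$ by the remaining coefficients, the
entries of $x$, and the $R+2n$ coordinates of $\tilde y$. All the coefficients
are algebraically independent over $k$, so
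$dN^2\leq\trdeg_k(x)+R+2n$. \qed

\section{The construction of a non-amenable algebraic skew field}

Let $k$, $d$ and $\epsilon$ be as in Theorem \ref{main}(b). The algebraic closure
of $k$ is countable, so by Proposition \ref{base} we may assume that $k$ is
algebraically closed. Fix a prime $\ell$ different from its characteristic.
Enumerate the trace polynomials over $k$ as $w_1,w_2,\dots$, and choose powers
$B_1<B_2<\dots$ of $\ell$ such that
$$\delta=\sum_{j=1}^\infty\frac1{B_j}<\epsilon\,.$$
For each $n$, apply Proposition \ref{key} to the finitely many $w_j$ with
$B_j\leq\ell^n$. We obtain division forms $\Delta_n$ over fields $Z_n$, and
tuples $x^{(n)}\in\Delta_n^d$, such that
\begin{equation}\label{large}
\trdeg_k(x^{(n)})\geq(d-\delta)\ell^{2n}-2n\,.
\end{equation}
For fixed $j$, the degree of $w_j(x^{(n)})$ over $Z_n$ is at most $B_j$ for all
large $n$.

Let $\omega$ be a non-principal ultrafilter on the natural numbers. The
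ultraproduct $\cd=\prod_\omega\Delta_n$ is a skew field, and
$\cz=\prod_\omega Z_n$ is a central subfield containing $k$. The matrix trace
restricts on $\Delta_n$ to the reduced trace, which takes values in $Z_n$. So we
obtain a $\cz$-linear map $\tau:\cd\to\cz$ with $\tau(1)=1$. Let $x\in\cd^d$ be
the class of the sequence $x^{(n)}$. Let $K\subseteq\cz$ be the field generated
over $k$ by the elements $\tau(u(x))$, where $u$ runs through all words, and
define
$$D=\mbox{the $K$-subalgebra of $\cd$ generated by }x_1,\dots,x_d\,.$$
Then $D$ is countable and $\tau(D)\subseteq K$.

\begin{proposition}\label{algebraic}
$D$ is a skew field, and it is algebraic over $K$.
\end{proposition}
\proof
Every element of $D$ has the form $c^{-1}w_j(x)$ with $c\in K^*$, so it suffices
to consider $w=w_j(x)$. By \L o\'s's theorem, $w$ is algebraic over $\cz$, of
some degree $b\leq B_j$. Write $w^b=\sum_{i<b}c_iw^i$ with $c_i\in\cz$. Then
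$$\sum_{i=0}^{b-1}c_i\,\tau(w^{i+a})=\tau(w^{b+a})\qquad(0\leq a<b)\,.$$
The functional $\tau$ is non-zero on the field $\cz[w]$, so the bilinear form
$\tau(uu')$ on this field is non-degenerate. The matrix of the linear system
above is its Gram matrix, hence it is invertible. Since the system has
coefficients in $K$, all $c_i$ lie in $K$. Thus $D$ is an algebraic $K$-algebra
without zero divisors, and so it is a skew field. \qed

\begin{proposition}\label{nonamenable}
If a finite tuple $z$ generates $D$ as an algebra over its center, then
$h_k(z;D)\geq d-\delta$.
\end{proposition}
\proof
Adding central elements to $z$ does not change the isoperimetric constant over
the center. By Proposition \ref{base} it does not change $h_k(z;D)$ either. So we
may assume that $z$ generates $D$ as a $K$-algebra. Let $A$ be the
$\cz$-subalgebra of $\cd$ generated by $z$. Then $D\subseteq A$, so
$$h_k(z;D)\geq h_k(z;A)=h_{\cz}(z;A)\,.$$

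Let $V\neq0$ be a finite dimensional $\cz$-subspace of $A$. Extend a basis
$v_1,\dots,v_m$ of $V$ to a basis $v_1,\dots,v_r$ of $V+\sum_iz_iV$. Express the
$v_j$ and the $x_p$ as polynomials in $z$ over $\cz$, and express the $z_iv_a$,
$a\leq m$, as $\cz$-linear combinations of the $v_j$. Only finitely many
coefficients $c_1,\dots,c_u\in\cz$ occur in these identities.

Choose representing sequences for all these elements. For $\omega$-almost every
$n$, the same identities hold in $\Delta_n$, and $v_1^{(n)},\dots,v_m^{(n)}$ are
independent over $Z_n$. Put $E_n=k(c_1^{(n)},\dots,c_u^{(n)})\subseteq Z_n$. As
$x^{(n)}$ lies in the $E_n$-algebra generated by $z^{(n)}$, we have
$$\trdeg_{E_n}(z^{(n)})\geq\trdeg_{E_n}(x^{(n)})\geq\trdeg_k(x^{(n)})-u\,.$$
Proposition \ref{expansion} and (\ref{large}) now give
$$\frac rm\geq d-\delta-\frac{2n+u}{\ell^{2n}}$$
for infinitely many $n$. Hence $r/m\geq d-\delta$. \qed

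The center of $D$ contains $K$, so Propositions \ref{algebraic} and
\ref{nonamenable} prove Theorem \ref{main}(b). Since $d-\epsilon>1$, the skew
field $D$ is non-amenable. Finally, let $a,b\in D$, and let $m$ be the degree of
$a$ over $K$. As $1,a,\dots,a^m$ are linearly dependent over the central field
$K$,
$$\sum_\pi{\rm sgn}(\pi)\,a^{\pi(0)}b\,a^{\pi(1)}b\cdots b\,a^{\pi(m)}=0\,,$$
where $\pi$ runs through the permutations of $\{0,\dots,m\}$. The words in this
sum are distinct and their coefficients are $\pm1$. So $a$ and $b$ do not freely
generate a free algebra over any subfield. This proves (c) and completes the
proof of Theorem \ref{main}.

\vskip 0.15in
\noindent{\bf Remark:} Transposing the matrices $x^{(n)}$ preserves
(\ref{large}). Hence Proposition \ref{nonamenable} also holds for the opposite
skew field, and $D$ is non-amenable on both sides. The countability of $k$ is
used to give each trace polynomial a positive cost $1/B_j$ while keeping the
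total cost small. For this reason the construction does not extend to uncountable
base fields.

\end{document}
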